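# The logarithmic Chowla, Elliott and Sarnak conjectures, and three consecutive power residues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-pretentious multiplicative function is Gowers uniform, of every order, on almost all intervals of length $H$ (in logarithmic density) as soon as $H\to\infty$. This gives the logarithmically averaged Chowla, Elliott and Sarnak conjectures. With the presieving method of Klurman and Mangerel, it also shows that the Lehmers' constant $\Lambda(k,3)$ is finite for every odd $k$.

## 1. Introduction

All multiplicative functions are bounded by 1 in modulus. Put $\mathbb D(f,g;X)^2=\sum_{p\le X}(1-\operatorname{Re}f(p)\overline{g(p)})/p$. Call $f$ *non-pretentious* if $\inf_{|t|\le X}\mathbb D(f,\chi n^{it};X)\to\infty$ for every Dirichlet character $\chi$.

**Theorem 1.** For each $s\ge2$ there is $c>0$ such that, for all non-pretentious multiplicative $f$ and all $H\ge100$,
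$$\limsup_{X\to\infty}\frac1{\log X}\int_1^X\|f\|_{U^s(x,x+H]}\frac{dx}x\ll_s(\log\log H)^{-c}.$$

**Theorem 2.** Let $f_1,\dots,f_k$ be multiplicative, with $f_1$ non-pretentious. Let $a_i,b_i\in\mathbb N$ satisfy $a_ib_j\ne a_jb_i$ for $i\neq j$. Then
$$\sum_{n\le X}\frac{f_1(a_1n+b_1)\cdots f_k(a_kn+b_k)}n=o(\log X).$$

This is the logarithmic Elliott conjecture. For the Liouville function $\lambda$ it is the logarithmic Chowla conjecture. By [T2, Theorem 1.8 and the remark after it], it implies the logarithmic Sarnak conjecture: $\sum_{n\le X}\lambda(n)a(n)/n=o(\log X)$ for every sequence $a$ of zero topological entropy. We make no claim about ordinary averages, or about windows $[X/\omega,X]$ with $\omega=X^{o(1)}$.

Let $r(k,m,p)$ be the least $r$ such that $r,\dots,r+m-1$ are all $k$-th power residues modulo the prime $p$, and let $\Lambda(k,m)=\limsup_p r(k,m,p)$.

**Theorem 3.** $\Lambda(k,3)<\infty$ for every odd $k$.

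### Previous results

Tao [T1] proved Theorem 2 for $k=2$, and a recent preprint [O] treats that case with ordinary averages. Tao and Teräväinen [TT1] proved the odd-order cases for $\lambda$, and more generally treated shifts when $f_1\cdots f_k$ does not weakly pretend to be a character. The four-point case for $\lambda$ and the general three-point case were open. Frantzikinakis and Host [FH] proved the logarithmic Sarnak conjecture for systems with countably many ergodic measures.

Local Gowers uniformity of all orders was known for $H\ge X^\theta$ [MRTTZ]. For $s=2$, after [MRT, W1], the record for $\lambda$ is $H\ge\exp((\log X)^{2/5+\varepsilon})$, due to Pilatte [P]. Under GRH, Walsh [W2] reached $H\ge(\log X)^{\psi(X)}$ with $\psi\to\infty$. These results hold at every scale $X$, but none reaches the range $H=(\log X)^\varepsilon$ that suffices for Chowla's conjecture in logarithmic form.

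It was known that $\Lambda(k,2)<\infty$ [Hi], that $\Lambda(k,3)=\infty$ for even $k$ [LL], that $\Lambda(k,m)=\infty$ for $k\ge2$ and $m\ge4$ [Gr], and that $\Lambda(3,3)<\infty$ [LLMS]. Theorem 3 decides finiteness in all remaining cases.

### Method

Klurman and Mangerel [KM] study the pairs $(f(n),g(n+1))$ in two moves. They expand a condition on the values into correlations and discard the non-pretentious terms by Tao's theorem. They then presieve by small primes, so that the pretentious terms become essentially constant. Section 7 runs this argument for triples. The missing input is Theorem 2, and most of the paper supplies it.

For Theorem 1 we show that the local Gowers norm barely decreases when $H$ is replaced by a much larger length, and iterate up to $X^\theta$. Each step first uses small primes to write a test function as an average of dilates of one that is structured on far longer intervals. This representation controls it on multiples of primes much larger than $H$, so that multiplicativity at those primes can be used.

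The ladder of prime ranges is modelled on [MR], and lifting on [MRT, W1, W2, P]. The use of low entropy comes from [T1, T2]. The decompositions follow [Go, TTV].

### Quoted results

**(Q1)** [MRTTZ, Theorem 1.5]. If $f$ is non-pretentious and $s,\theta$ are fixed, then $\int_X^{2X}\|f\|_{U^s(x,x+M]}dx=o(X)$ uniformly for $X^\theta\le M\le X^{1-\theta}$.

**(Q2)** [LSS, Theorem 1.2]. If $|u|\le1$ and $\|u\|_{U^s[M]}\ge\delta$, with $\delta<1/3$, then $|\mathbb E_{n\le M}u(n)\overline{F(g(n)\Gamma)}|\ge e^{-\mathcal L}$, where $\mathcal L=(\log1/\delta)^{O_s(1)}$. Here $g$ is a polynomial sequence on a nilmanifold $G/\Gamma$ of degree $s-1$, dimension at most $\mathcal L$ and complexity at most $e^{\mathcal L}$, and $F$ has Lipschitz norm at most $e^{\mathcal L}$.

Two further standard results are quoted in Section 7.

## 2. Lemmas on one interval

Fix $s\ge2$ and put $S=2^s$. The constants $c,C$ and all implied constants depend only on $s$ (or on $k$, in Lemmas 2.1 and 2.2) and may change. We write $t\sim Q$ for $Q<t\le2Q$, and $\mathcal C$ for conjugation. Put $\Delta_hu(n)=u(n)\overline{u(n+h)}$, iterated when $h$ is a vector.

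For a real *length* $M\ge2$ and finitely supported $u$, put
$$\Sigma u=\frac1M\sum_nu(n),\quad\Sigma_{b,y}u=\frac bM\sum_{n\equiv y\,(b)}u(n),\quad|u|_2^2=\Sigma|u|^2,\quad\hat u(\theta)=\Sigma\big(u\,e(-\theta\,\cdot)\big),$$
$$V_b(u)=\mathbb E_{y\,(b)}|\Sigma_{b,y}u-\Sigma u|^2=\sum_{0<a<b}|\hat u(a/b)|^2,\qquad|u|_U^S=M^{1-s}\sum_{h\in\mathbb Z^{s-1}}|\Sigma\Delta_hu|^2.$$
Thus $|\cdot|_U$ is the Gowers norm up to normalisation. A restriction $u(b\,\cdot+y)$ is normalised at length $M/b$. Expanding both sides gives
$$\frac bM\sum_{h\in b\mathbb Z}|\Delta_hu|_2^2=|u|_2^4+V_b(|u|^2),\tag1$$
$$\frac bM\sum_{h\in b\mathbb Z}|\Sigma\Delta_hu|^2=\frac1M\sum_{h\in\mathbb Z}\big(|\Sigma\Delta_hu|^2+V_b(\Delta_hu)\big).\tag2$$

**Lemma 2.1.** Let $G_t(n)=\prod_{i\le k}F_i(n+c_it)$, with $|F_i|\le1$ and integers $c_i=O(M/Q)$. If $\chi(n,t)$ is supported in a box with sides $O(M)$ and $O(Q)$, then
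$$\Big|\frac1{MQ}\sum_{n,t}\chi(n,t)G_t(n)\Big|^{2^k}\ll\frac1{MQ^{k+1}}\sum_{n,t}\sum_{g\in\mathbb Z^k}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\chi\Big(n-\sum_i\omega_ic_ig_i,\;t+\omega\cdot g\Big).$$

*Proof.* Apply Cauchy–Schwarz successively in the variables $n+c_it$, each of which takes $O(M)$ values. ∎

**Lemma 2.2.** Suppose also that $c_1=0$, that $F_1$ is supported in an interval $I$ of length $M$, and that $Z=\min(Q,M/Q)\ge2$. Then, summing over primes,
$$\frac1Q\sum_{q\sim Q}V_q(G_q)\ll Z^{-c}\log Q.$$

*Proof.* Let $\Theta_z(t)$ be the sum of $|\hat G_t(\theta)|^2$ over those $\theta\in t^{-1}\mathbb Z/\mathbb Z$ with reduced denominator $\operatorname{den}\theta>z$.

*Step 1: small $Q$.* We have $\Theta_z(t)=\Sigma(G_t\bar\chi_t)$, where $\chi_t(n)=\sum\hat G_t(\theta)e(\theta n)$ over the same $\theta$. The corresponding sum over all of $d^{-1}\mathbb Z/\mathbb Z$ is $\Sigma_{d,n}G_t=O(1)$. Möbius inversion therefore gives $\chi_t\ll\tau(t)^2$.

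Apply Lemma 2.1 to $1_I(n)\overline{\chi_t(n)}$, and write $t_\omega=t+\omega\cdot g$. For fixed $t,g$ we sum, over an interval, a function of $n$ with period $O(Q^{2^k})$. Its mean vanishes unless $(t_0,\prod_{\omega\ne0}t_\omega)>z$. This forces some $(t_0,t_\omega)>z^{2^{-k}}$, which happens for $O(Q^{k+1}z^{-2^{-k}})$ pairs $(t,g)$. Hence
$$\frac1Q\sum_{t\sim Q}\Theta_z(t)\ll_\varepsilon Q^\varepsilon\big(z^{-2^{-k}}+Q^{2^k}/M\big)^{2^{-k}}.\tag3$$
With $z=Q$ this gives $\mathbb E_{q\sim Q}V_q(G_q)\ll Q^{-c}$ whenever $M\ge Q^{2^k+1}$.

*Step 2: inserting a prime factor.* Let $z<P$ and $\varrho(t)=\mathbb E_{p\sim P}\,p1_{p\mid t}-1$. We claim that, for a large constant $C_1$,
$$\frac1Q\sum_{t\sim Q}\varrho(t)\Theta_z(t)\ll z^2P^{-c}\qquad(Q\ge P^{C_1}).\tag4$$
With $a/d$ running over reduced fractions modulo 1,
$$\Theta_z(t)=\frac tM\sum_{|h|\le M/Q}\Sigma\Delta_{ht}G_t-\sum_{a/d:\,d\le z}\frac{1_{d\mid t}}M\sum_{|h|\le M}e(ah/d)\,\Sigma\Delta_hG_t.$$
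Remove the factor $t/Q$ by partial summation, and expand $1_{d\mid t}$ in additive characters. It remains to apply Lemma 2.1, with $2k$ factors, to $\chi=1_I(n)1_J(t)e(\alpha t)\varrho(t)$, where $J$ is an interval.

On the right of Lemma 2.1 the phases cancel, and for fixed $n$ the point $(t,g)$ ranges over a convex set. Up to an error $P^{O(1)}/Q$, we therefore need the mean of $\prod_\omega(p_\omega1_{p_\omega\mid t_\omega}-1)$ over a full period, averaged over the primes $p_\omega\sim P$. This mean factors over the distinct primes. A prime occurring once contributes 0. A prime occurring $r\ge2$ times contributes $O(P^{r-2})$, since any two forms $t_\omega$ are independent modulo it. Such a coincidence has probability $O((\log P/P)^{r-1})$. This proves (4).

*Step 3: recursion.* By (4), we may replace $Q^{-1}\sum_{t\sim Q}\Theta_z(t)$ by $\mathbb E_{p\sim P}(p/Q)\sum_{t\sim Q/p}\Theta_z(pt)$.

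By Parseval, the frequencies with $\operatorname{den}(p\theta)>z$ contribute the average over $y\bmod p$ of $\Theta_z(t)$, formed with the functions $F_i(p\,\cdot+y)$. This is the original problem with $(Q/p,M/p)$ in place of $(Q,M)$.

The other frequencies have the form $a/d+j/p$ with $d\le z$ and $p\nmid j$. They contribute at most $\sum_{a/d}V_p(G_{pt}\,e(-a\cdot/d))$. For each fixed $t\le2Q/P$, Step 1 bounds the average of this over $p$ by $O(z^2P^{-c})$.

Take $P$ to be a small power of $Z$, and $z$ a small power of $P$. After $O(\log Q)$ iterations we reach $Q<P^{C_1}$, with $M/Q$ unchanged, and (3) gives $O(Z^{-c})$. Finally, $\Theta_z(q)=V_q(G_q)$ for primes $q>z$. ∎

We need a substitute for $|\cdot|_U$ that behaves well on functions bounded only in $L^2$. Define seminorms
$$N_1(u)=|\Sigma u|,\qquad N_j(u)=\sup_w\frac1M\sum_hN_{j-1}\big(u\,\overline{w(\cdot+h)}\big),\qquad N(u)=\sup_JN_s(u1_J).$$
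Here $J$ ranges over intervals, and $w$ over functions with $|w|_2\le1$ supported in an interval of length $M$. Clearly $N(u)\ll\Sigma|u|$. If $|F|\le1$ is supported in an interval of length $M$, then
$$\langle u;F\rangle_U:=M^{-s-1}\sum_{n}\sum_{h\in\mathbb Z^s}u(n)\prod_{\omega\ne0}\mathcal C^{|\omega|}F(n+\omega\cdot h)\ll N(u).\tag5$$
To see this, group the factors by the last non-zero coordinate of $\omega$.

Call $u$ *$\delta$-biased of order $j$* if $|\Sigma\Delta_hu|\ge\delta$ for at least $\delta M^{j-1}$ vectors $h\in\mathbb Z^{j-1}$.

**Lemma 2.3.** Let $0<\delta\le1/2$, and let $u$ be supported in an interval of length $M$, with $|u|_2\le1/\delta$. If $N(u)\ge\delta$, then $u$ is $\delta^{O(1)}$-biased of order $s$, and so $|u|_U\ge\delta^{O(1)}$. If $u$ is $\delta$-biased of order $s$, then $N(u)\ge\delta^{O(1)}$.

*Proof.* Say *large* for $\gg\delta^{O(1)}$, *bounded* for $\ll\delta^{-O(1)}$, and *many* for a large proportion.

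The seminorm $N_s$ is invariant under multiplication by $e(\theta n)$, which can be absorbed into $w$. Replacing $1_J$ by a trapezoid and using Fourier inversion, we see that $N_s(u)$ is large if $N(u)$ is. So it suffices to prove both assertions for $N_j$, by induction on $j$. The case $j=1$ is trivial.

Suppose $N_j(u)$ is large, with witness $w$. We have $N_{j-1}(u\overline{w(\cdot+h)})\ll|u|_2$ and $M^{-1}\sum_h|u\overline{w(\cdot+h)}|_2^2\le|u|_2^2$. So the induction hypothesis applies for many $h$. Hence $|\Sigma(\Delta_ku\,\overline{\Delta_kw(\cdot+h)})|$ is large for many $(h,k)\in\mathbb Z\times\mathbb Z^{j-2}$.

By (1) with $b=1$ and Markov's inequality, applied one coordinate at a time, we may discard those $k$ for which $a=\Delta_ku$ or $a'=\Delta_kw$ has unbounded $L^2$ norm. Now
$$\sum_h|\Sigma(a\,\overline{a'(\cdot+h)})|^2=\sum_h\Sigma\Delta_ha\cdot\overline{\Sigma\Delta_ha'},$$
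and every factor on the right is bounded. So $|\Sigma\Delta_h\Delta_ku|$ is large for many $(h,k)$.

Conversely, suppose $u$ is biased of order $j$. For many $h$, the function $\Delta_hu$ is biased of order $j-1$ and has bounded norm. Apply the induction hypothesis and take $w=u/|u|_2$. ∎

**Lemma 2.4.** For $0<\delta<1/3$ and an integer $M\ge2$, there is a family $\mathcal F$ of at most $M^{\mathcal L}$ subsets of $[M]$, closed under intersection with intervals, with the following property. If $u:[M]\to\mathbb C$ has $|u|\le1$ and $|u|_U\ge\delta$, then $|\Sigma(u1_E)|\ge e^{-\mathcal L}$ for some $E\in\mathcal F$. Here $\mathcal L=(\log1/\delta)^{O(1)}$.

*Proof.* We discretise (Q2), allowing $\mathcal L$ to grow. The filtered nilmanifold is determined by the dimensions of the filtration and the rational structure constants of its Mal'cev basis, which gives $e^{\mathcal L}$ choices. By Baker–Campbell–Hausdorff, products and powers are given in Mal'cev coordinates by polynomials of degree at most $\mathcal L$ with coefficients at most $e^{\mathcal L}$.

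Write $g(n)=\prod_ig_i^{\binom ni}$ with $g_i\in G_i$. Multiplying on the right by $\gamma_i^{\binom ni}$, with $\gamma_i\in\Gamma\cap G_i$, for $i=0,1,\dots$ in turn, puts the coordinates of every $g_i$ in $[0,1)$. Rounding them to a grid of mesh $M^{-\mathcal L}$ preserves half of the correlation and leaves $M^{\mathcal L}$ sequences $g$.

Split the fundamental domain into $e^{\mathcal L}$ cubes, on each of which $F$ is nearly constant. By pigeonholing, $u$ correlates with the set of $n$ for which $g(n)\Gamma$ lies in one of the cubes. Let $\mathcal F$ consist of all such sets, intersected with all intervals. ∎

## 3. The main step

Let $d\mu=dx/(x\log X)$ on $[X^{1/2},X^3]$. At length $M$, put $u_x=u1_{(x,x+M]}$ and
$$\|u\|_{U(M)}^S=\int|u_x|_U^S\,d\mu,\qquad[u]_M=\int N(u_x)\,d\mu.$$

**Proposition 3.1.** Let $f$ be multiplicative and $F=f1_{(X,X^2]}$. Put
$$Y=\min(\log H,\ \log X/\log H),\qquad L=\log Y/\log\log Y.$$
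If $Y$ is large enough, there is $M$ with $L\le\log\log M-\log\log H\le3L$ and
$$\|F\|_{U(H)}\le\|F\|_{U(M)}+O(L^{-c}).$$

*Deduction of Theorem 1.* We may assume $H$ is large. Fix a small $\theta>0$ and iterate from $H_0=H$ until $H_j>X^\theta$. The last length is at most $X^{1/2}$, since $e^{3L}\le Y/2$.

With $u_j=\log\log H_j$ we have $\log Y_j=\min(u_j,\log\log X-u_j)$. Only $O(i)$ indices $j$ have $\log Y_j\in[2^i,2^{i+1})$, because each such step increases $u_j$ by $\gg2^i/i$. The errors therefore sum to $O((\log\log H)^{-c}+(\log1/\theta)^{-c})$.

By (Q1), the last norm tends to 0 as $X\to\infty$. Let $\theta\to0$, apply Hölder's inequality, and cover $[1,X]$ by the windows $(X^{2^{-j-1}},X^{2^{-j}}]$. ∎

The proof of Proposition 3.1 runs to the end of Section 6.

**Sizes.** Note that $e^{O(L)}=Y^{o(1)}$. Let $\sigma>0$ be a small constant, chosen in Proposition 4.2, and put
$$\ell=\lceil e^{4L}\rceil,\quad\kappa=e^{-20L},\quad K_0=e^{Y^\sigma},\quad\eta=e^{-Y^{2\sigma}},\quad P_0=H^{e^{-L}},\quad c_0=\frac1{10S}.$$
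Then $\log P_0\ge(\log H)^{1-o(1)}\ge Y^{1-o(1)}$. A quantity is *moderate* if it is at most $\exp(e^{O(L)})$, and *negligible* if it is at most $K_0^{-\exp(-O(L))}$. A moderate multiple of a negligible quantity is negligible.

All lengths used below are $H^{e^{O(L)}}=X^{o(1)}$. All functions that we construct, apart from the majorants $\nu$, are supported in $[X^{1-o(1)},X^{2+o(1)}]$. The inner product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_k$ use the weight $1/(n\log X)$ on $[X^{1/2},X^3]$, and $\|\cdot\|=\|\cdot\|_2$.

**Multipliers.** A *block* $R$ is the set of primes in $(P,\bar P]$, where $\bar P=P^{1+\kappa}$. Fill $[H^{e^{-L}},H^{e^{-L/2}}]$ with as many consecutive *small blocks* as fit, and $[H^{e^L},H^{e^{2L}}]$ with *large blocks*. By Mertens' theorem, $L_R=\sum_{p\in R}1/p\asymp\kappa$, and $\sum_RL_R\asymp L$ for each of the two families. A random prime of $R$ equals $p$ with probability $\pi_p=1/(pL_R)\le P^{-0.9}$.

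A *multiplier* is a product $b=p_1\cdots p_m$ of $0\le m\le1/\kappa$ independent random primes from specified blocks. We write $b_{\min}$ and $b_{\max}$ for the products of the lower and upper endpoints of those blocks. The expectation $\mathbb E_b$ always omits non-squarefree $b$. Among the primes of one or two multipliers, a repetition has probability at most $P_0^{-1/2}$.

The *majorant* $\nu(n)=\mathbb E_b\,b1_{b\mid n}$ is at most $\prod_j\omega_{R_j}(n)/L_{R_j}$, where $\omega_R$ counts prime divisors in $R$. Expanding the $k$-th power gives $\|\omega_R\|_k\ll k$, so $\|\nu\|_Y$ is moderate. Hence there is a moderate $B_0\ge2$ such that, for all multipliers,
$$\|\nu^k1_{\nu>B_0}\|_1\le e^{-Y}\qquad(0\le k\le4S).\tag6$$

**Operators.** Let $f_*$ be completely multiplicative and unimodular, with $f(p)=|f(p)|f_*(p)$. Define
$$D_bu(n)=\overline{f_*(b)}\,u(bn),\qquad U_bu(n)=f_*(b)\,b1_{b\mid n}\,u(n/b).$$
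These operators are adjoint, $\|U_bu\|_1=\|u\|_1$, and $D_bU_a=U_aD_b$ if $(a,b)=1$. Put $A_R=\mathbb E_{p\in R}D_p$ and $T_R=\mathbb E_{p\in R}U_p$. Cauchy–Schwarz and (6) give
$$\|\mathbb E_bU_b\psi\|^2\le B_0\|\psi\|^2+1\qquad\text{if }|\psi|\le K_0^4.\tag7$$

**Atoms.** Let $\mathcal A(M)$ be the set of $\phi$ with $|\langle u,\phi\rangle|\le[u]_M$ for all $u$. We call its elements *atoms*. They are $O(1)$ pointwise, since $[u]_M\ll\|u\|_1$.

**Lemma 3.2.**

(a) If $b\ge1$ and $M'\ge bM$, then $[U_bu]_{M'}\ll[u]_M$. Hence $D_b\mathcal A(M')\subset C\mathcal A(M)$.

(b) If $|u|\le1$ and $M'\le M$, then $\|u\|_{U(M)}^S\le\|u\|_{U(M')}^S+O(M'/M+1/M'+X^{-1/3})$.

(c) For any $v$ and $K>0$ there is $g\in K\mathcal A(M)$, the *$(K,M)$-projection* of $v$, with
$$\|g\|,\ \|v-g\|\le\|v\|,\qquad[v-g]_M\le\|v\|^2/K,\qquad\|g\|^2\le\operatorname{Re}\langle g,v\rangle.$$

*Proof.* (a) Indicate lengths by superscripts. We have $M'N_j^{M'}(U_bu)\ll bM\,N_j^M(u)$ by induction on $j$: split the support of $w$ into $O(M'/M)$ progressions of difference $b$ with at most $M$ terms, and sum the $\ell^2$ norms of the pieces by Cauchy–Schwarz. Since $u=M^{-1}\int u_x\,dx$, this gives
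$$N^{M'}\big((U_bu)_{x'}\big)\ll\frac b{M'}\int_{|bx-x'|\le M'}N^M(u_x)\,dx.$$
Now integrate over $x'$.

(b) Up to $O(1/M)$, $|u_x|_U^S$ is a fixed constant times $\mathbb E\prod_\omega\mathcal C^{|\omega|}u(n_\omega)$, where $(n_\omega)$ is a random parallelepiped in $(x,x+M]$. Adding an independent random parallelepiped in $(0,M']$ changes its law by $O(M'/M)$. Apply the Gowers–Cauchy–Schwarz inequality to the small parallelepiped, then AM–GM, and integrate over $x$.

(c) Let $g$ be the point nearest to $v$ among the elements of $K\mathcal A(M)$ supported in the interval spanned by the support of $v$. Since $[u1_J]_M\le[u]_M$, atoms may be restricted to intervals. So Hahn–Banach gives $\operatorname{Re}\langle v-g,g\rangle=K[v-g]_M$. Now expand $\|v\|^2$. ∎

Call $\psi$ *simple at length $M$* if $|\psi|\le1$ and the sequence $\psi$ contains at most $H^{Y^{1/4}}$ distinct words of length $\lceil M\rceil$.

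**Lemma 3.3.**

(a) Every $\phi\in\mathcal A(M)$ is within $\varepsilon$, in $L^1$, of $K$ times a convex combination of functions that are simple at length $M$. Here $\log K=(\log1/\varepsilon)^{C}$, and we assume $\varepsilon<1/3$ and $\log K\le Y^{1/5}$.

(b) If $|F|\le1$, there is $g$, simple at length $M$, with $|(F-g)_x|_U\ll1/L$ for all $x$.

*Proof.* Cut $\mathbb Z$ into cells of length $\lceil M\rceil$, and place a copy of the family $\mathcal F$ of Lemma 2.4 on each cell.

(a) Take $\delta=\varepsilon^C$. Let $\mathcal G$ consist of the functions that equal some $\zeta1_E$, with $E\in\mathcal F$ and $\zeta\in\{0,\pm1,\pm i\}$, on each cell meeting the support of $\phi$, and vanish elsewhere. These functions are simple.

If (a) fails, Hahn–Banach gives $|u|\le1$, supported on those cells, with
$$\operatorname{Re}\langle u,\phi\rangle>\varepsilon+K\max_{\psi\in\mathcal G}\operatorname{Re}\langle u,\psi\rangle.$$
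Then $[u]_M\ge\varepsilon$. By Lemmas 2.3 and 2.4, the maximum is at least $\exp(-(\log1/\varepsilon)^{O(1)})$. This contradicts $\langle u,\phi\rangle\ll1$.

(b) Take $\delta=1/L$ and $\rho=e^{-\mathcal L}$. On each cell start from $g=0$. While some $E\in\mathcal F$ has $|\Sigma((F-g)1_E)|\ge\rho$, add $\frac\rho2\zeta1_E$ to $g$, for a suitable $\zeta$, and project the values onto the unit disc. Each step lowers $|F-g|_2^2$ by at least $\rho^2/4$. So there are at most $(5|\mathcal F|)^{4/\rho^2}\le M^{e^{O(L)}}$ outcomes, and $g$ is simple. At the end, by Lemma 2.4, $F-g$ has Gowers norm $O(\delta)$ on every subinterval of a cell. ∎

## 4. Restriction to multiples

**Lemma 4.1.** Let $b$ be a multiplier. Let $\Phi_{\theta,b}:\mathbb Z/b\mathbb Z\to\mathbb C$ be given for at most $H^{Y^{1/3}}$ labels $\theta$. Suppose that, for all $d\mid b$, the mean of $|\Phi_{\theta,b}|$ on each class modulo $d$ is at most $d^{1/10}$. Then
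$$\int\max_\theta\Big|\mathbb E_b\big(\Phi_{\theta,b}(\lfloor x\rfloor)-\mathbb E_y\Phi_{\theta,b}(y)\big)\Big|\,d\mu\le P_0^{-1/10}.$$

*Proof.* Write $b=p_1\cdots p_m$ with $p_j\in(P_j,\bar P_j]$. Inclusion–exclusion on conditional means gives $\Phi_{\theta,b}=\sum_{J\subset[m]}\Phi_{\theta,b,J}$. The term indexed by $J$ depends only on the residues modulo $p_j$ for $j\in J$, has mean zero in each of them, and is at most $\prod_{j\in J}2\bar P_j^{1/10}$.

Fix $\theta$ and $J\ne\emptyset$. Put $Z(x)=\mathbb E_b\Phi_{\theta,b,J}(\lfloor x\rfloor)$ and $t=\lceil Y^{1/2}\rceil$, and expand $\int|Z|^{2t}d\mu$ over $2t$ independent copies of $b$. Each product has period at most $b_{\max}^{2t}\le X^{1/10}$. Its integral is therefore $5/2$ times its mean, with an error $O(X^{-1/3})$ times its supremum.

The mean vanishes unless each of the $2t|J|$ primes involved occurs at least twice. There are at most $(2tm)^{2t|J|}$ patterns of coincidences. By Hölder's inequality, $r\ge2$ independent primes all coincide with probability at most the product of the square roots of their largest point masses. So each pattern has probability at most $\prod_{j\in J}P_j^{-0.9t}$, a bound which exceeds $X^{-1/3}$. Hence
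$$\|Z\|_{L^{2t}(\mu)}\ll\prod_{j\in J}4tm\,\bar P_j^{0.1}P_j^{-0.45}\le P_0^{-0.3|J|}.$$
Taking the maximum over $\theta$ costs a factor $H^{Y^{1/3}/2t}\le P_0^{0.1}$. Now sum over $J$. ∎

Call $r$ *tame at length $M$* if
$$r=\mathbb E_aU_a\psi+g+g',$$
where $a$ is a multiplier with $a_{\max}\le M^{c_0}$, $\psi\in K_0^3\mathcal A(M/a_{\min})$, $g\in K_0^3\mathcal A(M)$, and $g'$ is simple at length $M$. Any of the three terms may be absent. Let $r^{(b)}$ be the same expression with the terms $(a,b)>1$ omitted.

**Proposition 4.2.** Let $r$ be tame at length $M$, and let $b$ be a multiplier with $b_{\max}\le M/H^{1/10}$. Let
$$G(n)=\prod_{i\le k}\mathcal C^{e_i}r_x(n+\omega_i\cdot h),\qquad k\le S/2,\quad\omega_i\in\{0,1\}^{s-1},\quad\omega_1=0,$$
and define $G^{(b)}$ likewise from $r^{(b)}$.

(a) If each coordinate of $h$ is uniform on $[-M,M]\cap\mathbb Z$ or on $[-M,M]\cap b\mathbb Z$, then $\int\mathbb E_{b,h}V_b(G)\,d\mu\le\eta^2$. This also holds for every $r$ with $|r|\le1$.

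(b) If all coordinates are of the second kind, then $\int\mathbb E_{b,h}|\Sigma_{b,0}G^{(b)}-\Sigma G|^2d\mu\le\eta$.

*Proof.* (a) We have $|r|\ll K_0^3(1+\nu)$, where $\nu$ is the majorant of $a$, and $V_b(u)\ll|u|_2^2$. By (6) and Hölder's inequality we may set $r=0$ wherever $\nu>B_0$, at a cost $e^{-cY}$. With $d_j=p_1\cdots p_{j-1}$,
$$V_b(G)=\sum_j\mathbb E_{y\,(d_j)}V_{p_j}\big(G(d_j\cdot+y)\big).$$
In the $j$-th term, fix all primes except $p_j$, and restrict to $p_j\sim Q$. Write each coordinate of the second kind as $bh'$, and enlarge the range of $h'$ to $|h'|\le M/(Qb/p_j)$. Fix these $h'$ and the remaining coordinates.

Lemma 2.2 now applies at length $M/d_j$, with $Z\gg P_0$. Summing over $j$ and $Q$ gives $O(K_0^3B_0)^S(\log H)^{O(1)}P_0^{-c}$, which suffices.

(b) For functions $F_1,\dots,F_{2k}$, possibly depending on $b$, form $G_1$ from the first $k$ and $G_2$ from the last $k$, in the way $G$ is formed from $r$. Put
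$$\mathcal B(y)=\mathbb E_h\,(\Sigma_{b,y}-\Sigma)G_1\cdot\overline{(\Sigma_{b,y}-\Sigma)G_2},\qquad\mathcal E=\int\mathbb E_b\big(\mathcal B(0)-\mathbb E_y\mathcal B(y)\big)\,d\mu.$$
It suffices to prove $\mathcal E\ll\eta^2$ when every $F_i=r^{(b)}$. Indeed, in that case $\mathbb E_y\mathcal B(y)=\mathbb E_hV_b(G^{(b)})$. Moreover $\mathbb E_b\|r-r^{(b)}\|_1\ll K_0^3P_0^{-1/2}$, so (6) gives $\int\mathbb E_{b,h}|G-G^{(b)}|_2^2\,d\mu\le\eta^2$, and (a) completes the proof.

By multilinearity, at the cost of a factor $O(K_0^{3S})$, we may take $F_i=\mathbb E_{a_i}1_{(a_i,b)=1}U_{a_i}\psi_i$. Here $a_i$ is 1 or a copy of $a$, and $\psi_i$ is an atom or is simple. Let $\nu_i$ be the majorant of $a_i$.

*Reduction to simple functions.* For $i=1,\dots,2k$ in turn, replace $\psi_i$, if it is an atom, by its approximation from Lemma 3.3(a). Call the resulting coefficient $K_i$, and use the accuracy $\varepsilon_i=e^{-Y^{3\sigma}}/(K_1\cdots K_{i-1})$. We choose $\sigma$ so small that every $\log K_i\le Y^{1/5}$.

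To estimate the error, bound $|\mathcal E|$ by the integral of $\prod_i|F_i(n_i)|$ against the positive measure obtained by changing each minus sign to plus. This measure has bounded mass. Given $b$, it integrates a non-negative function $\varphi(n_i)$ to $O(\|\varphi\|_1+\|D_b\varphi\|_1)$, because $h\in(b\mathbb Z)^{s-1}$. Since $D_b$ commutes with the $U_{a_i}$ that occur, both $|F_i|$ and $|D_bF_i|$ are at most $\nu_i\sup|\psi_i|$. By (6), the error $e$ in $\psi_i$ satisfies
$$\|e\|_1+\mathbb E_b\|D_be\|_1\ll B_0\varepsilon_i+e^{-Y/2}.$$
Using (6) again for the other factors, the $i$-th replacement changes $\mathcal E$ by $O(B_0^Se^{-Y^{3\sigma}}+e^{-cY})$. This is acceptable. So it is enough to prove $\mathcal E\ll P_0^{-1/20}$ when all the $\psi_i$ are simple.

*Simple functions.* Fix the $a_i$. Put $W=\prod a_i\le M^{1/10}$ and $W'=\operatorname{lcm}(a_i)$. Only $b$ coprime to $W$ contribute. Let the label $\theta(x)$ be the tuple of functions $j\mapsto(U_{a_i}\psi_i)_x(\lfloor x\rfloor+j)$. There are at most $H^{Y^{1/3}}$ labels, and $\mathcal B(y)=\Phi_{\theta(x),b}(\lfloor x\rfloor-y)$ for suitable functions $\Phi_{\theta,b}$.

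For fixed $h$ and $h'$, the function $|G_1(n)G_2(n+h')|$ is at most $W$ and is supported on one class modulo $W'$. Expand $\mathcal B(y)$ into four double sums over $n$ and $n+h'$, and sum over $n$ first. For $d\mid b$, the mean of $|\mathcal B(y)|$ on any class modulo $d$ is then
$$\ll\frac dM\,W\Big(\frac M{dW'}+1\Big)\ll\frac W{W'}\,d^{1/10},$$
since $d\le M$. Lemma 4.1 gives $\mathcal E\ll P_0^{-1/10}\,\mathbb E(W/W')$. Finally, $\mathbb E(W/W')\ll\|\prod\nu_i\|_1$, which is moderate. ∎

**Proposition 4.3.** Let $r,M,b$ be as in Proposition 4.2.

(i) $\mathbb E_b\|D_br^{(b)}\|^2=\|r\|^2+O(\eta^{1/2})$.

(ii) If $\|r\|\le B$ and $B\ge1$, then $\mathbb E_b[D_br^{(b)}]_{M/b}\ll B([r]_M+\eta)^c$.

(iii) If $g$ is simple at length $M$, then $\mathbb E_b\|D_bg\|_{U(M/b)}^S=\|g\|_{U(M)}^S+O(\eta^{1/2})$.

(iv) If $|F|\le1$, then $\int\mathbb E_b\mathbb E_{y\,(b)}|F_x(b\cdot+y)|_U^S\,d\mu=\|F\|_{U(M)}^S+O(\eta)$.

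*Proof.* Part (i) is Proposition 4.2(b) with $G=|r_x|^2$. The left side of (iii) equals
$$\int\mathbb E_b(b/M)^{s-1}\sum_{h\in(b\mathbb Z)^{s-1}}|\Sigma_{b,0}\Delta_hg_x|^2\,d\mu.$$
Replace $\Sigma_{b,0}$ by $\Sigma$ using 4.2(b). Then remove the conditions $b\mid h_i$ one at a time, using (2) and 4.2(a). Part (iv) is the same, but needs only 4.2(a).

For (ii), rescale so that $B=1$. Suppose the left side is at least $\delta$, where $\eta^c\le\delta\le1/2$ with $c$ small. We use *large*, *bounded* and *many* as in Lemma 2.3.

By (i) and Lemma 2.3, $|\Sigma_{b,0}\Delta_hr_x^{(b)}|$ is large for many $(x,b,h)$ with $h\in(b\mathbb Z)^{s-1}$. By 4.2(b), so is $|\Sigma\Delta_hr_x|$. We show that this remains true when one more coordinate is allowed to range over $\mathbb Z$.

Let $k$ denote the other coordinates, and put $u=\Delta_kr_x$. Apply (1), 4.2(a) and Markov's inequality one coordinate at a time. This lets us discard the triples $(x,b,k)$ for which $|u|_2$ is unbounded. By (2) and 4.2(a), $M^{-1}\sum_{h\in\mathbb Z}|\Sigma\Delta_hu|^2$ is large for many of the remaining triples. Since $|\Sigma\Delta_hu|\le|u|_2^2$, many of its terms are large.

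After $s-1$ such steps, $r_x$ is biased and has bounded $L^2$ norm for many $x$. Lemma 2.3 gives $[r]_M\gg\delta^{O(1)}$. ∎

## 5. Lifting

For $B\ge2$ and $\gamma\ge1$, call $\psi$ *$(B,\gamma)$-structured at length $M$* if $\|\psi\|\le B$, $\psi\in BK_0\mathcal A(M)$, and, for every $0<\varepsilon\le1$, $\psi$ is within $\varepsilon$ in $L^2$ of $(B/\varepsilon)^\gamma\mathcal A(M)$. We say just *structured* if $B$ is moderate and $\gamma\le e^{O(L)}$. Three facts will be used repeatedly.

**(S1)** Being structured is preserved by shortening the length, and by linear combinations whose coefficients have moderate absolute sum.

**(S2)** Let $A=A_R$ with $R=(P,\bar P]$. Suppose $j\le1/\kappa$ and $\bar P^j\le M/H^{1/10}$. By 4.3(i),
$$\|A^j\psi\|\le\|\psi\|+O(\eta^{1/4})\qquad\text{for }\psi\in K_0^2\mathcal A(M).$$
With Lemma 3.2(a), this shows that $A^j$ maps functions structured at length $M$ to functions structured at length $M/\bar P^j$. (For $\varepsilon\le1/K_0$, a structured function is its own approximant.)

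**(S3)** If $\|u\|$ is moderate, $[u]_M$ is negligible, and $\psi$ is structured at length at least $M$, then $\langle u,\psi\rangle$ is negligible. Indeed, it is $O(\varepsilon\|u\|+(B/\varepsilon)^\gamma[u]_M)$ for every $\varepsilon\le1$. In particular, if $u$ is itself structured at length $M$, then $\|u\|$ is negligible.

**Proposition 5.1.** Let $\psi$ be structured at length $M_0$, with parameters $(B,\gamma)$, and let $a$ be a multiplier. Put $M^+=M_0a_{\min}$. Suppose $M^-\le M^+$ and $a_{\max}\le\min((M^-)^{c_0},M^-/H^{1/10})$. Then there is a *lift* $\Psi$, which is $(B_0B,C\gamma)$-structured at length $M^+$, with
$$[\mathbb E_aU_a\psi-\Psi]_{M^-}\ll(B_0B)^2K_0^{-c/\gamma}.$$

*Proof.* Put $v=\mathbb E_aU_a\psi$ and $B'=B_0B$, so that $\|v\|\le B'$ by (7). With $b$ distributed as $a$, let $\Omega=\mathbb E_b\langle D_bv^{(b)},\psi\rangle$.

Let $g$ be the $(K,M)$-projection of $v$, where $M\in\{M^-,M^+\}$ and $1\le K\le K_0^2$. Then $r=v-g$ is tame at length $M$. Approximating $\psi$ and using 4.3(i) and (ii),
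$$\Omega-\langle g,v\rangle=\mathbb E_b\langle D_br^{(b)},\psi\rangle\ll\varepsilon B'+(B/\varepsilon)^\gamma B'(B'^2/K)^c.$$
The choice $\varepsilon=BK^{-c/2\gamma}$ bounds this by $O(E_K)$, where $E_K=B'^3K^{-c/2\gamma}$. (If this $\varepsilon$ exceeds 1, the trivial bound $O(BB')$ suffices.) In particular, $\|g\|^2\le\operatorname{Re}\Omega+O(E_K)$.

For $K\le K_0$, let $g_K$ be the $(K,M^+)$-projection. Let $g'$ be the $(K_0^2,M^-)$-projection. Then
$$\langle g_K,g'\rangle=\langle g_K,v\rangle+O(KB'^2/K_0^2)=\Omega+O(E_K).$$
Expanding the square gives $\|g_K-g'\|^2\ll E_K$.

Take $\Psi=g_{K_0}$. We have $\|\Psi-g_K\|^2\ll E_K$ for all $K\le K_0$, so $\Psi$ is $(B',C\gamma)$-structured. Also $[v-\Psi]_{M^-}\ll[v-g']_{M^-}+\|g'-\Psi\|$, which gives the stated bound. ∎

**Proposition 5.2.** Let $\phi\in C\mathcal A(H)$, let $R=(P,\bar P]$ be a small block, and put $A=A_R$, $T=T_R$. There is $\Psi$, structured at length $H^{9/10}\bar P^\ell$, with
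$$\|A\phi-A^\ell\Psi\|\ll\ell^{-1/2}.$$

*Proof.* For $0\le j\le3\ell^3$, put $M_j^-=H^{1/5}\bar P^j$. Note that $\bar P^j\le P^{j+1}$ and $\bar P=H^{o(1)}$.

*Step 1: there are $\Psi_j$, structured at length $HP^j$, with $[T^j\phi-\Psi_j]_{M_j^-}$ negligible.*

Take $\Psi_0=\phi$. For $j\ge1$ put $m=\max(1,\lfloor c_0j\rfloor)$. Let $\Psi_j$ be the lift of $\Psi_{j-m}$ by a product $a$ of $m$ primes of $R$, with $M^-=M_j^-$. Then
$$T^j\phi-\Psi_j=T^m(T^{j-m}\phi-\Psi_{j-m})+(T^m-\mathbb E_aU_a)\Psi_{j-m}+(\mathbb E_aU_a\Psi_{j-m}-\Psi_j).$$
The first term loses only a constant factor, by Lemma 3.2(a). The second has $L^1$ norm $O(K_0^2P_0^{-1/2})$. The recursion has depth $O(\log\ell)=O(L)$. So $\Psi_j$ has parameters $(B_0^{O(L)},C^{O(L)})$, and the errors are negligible, uniformly in $j$.

*Step 2: the functions $\phi_j=A^j\Psi_j$ are structured at length $H^{9/10}$, and $[\phi_{j+1}-TA\phi_j]_{H^{1/5}}$ is negligible.*

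The first claim is (S2). Fix $j$. For $0\le i\le j+1$, let $\Xi_i$ be the lift of $\psi_i=A^i\Psi_j$ by one prime of $R$, with $M^-=M^-_{j+1-i}$. It is structured at length $H^{9/10}\bar P^{j-i}$.

For $i\le j$, put $r=T\psi_i-\Xi_i$. Since $D_p$ and $U_q$ commute for $p\ne q$,
$$\mathbb E_pD_pr^{(p)}=T\psi_{i+1}-A\Xi_i-\sum_{p\in R}\pi_p^2U_pD_p\psi_i.$$
The last sum has negligible $L^1$ norm. So 4.3(ii) shows that $[\Xi_{i+1}-A\Xi_i]_{M^-_{j+1-i}}$ is negligible. This difference is structured at that length, so $\|\Xi_{i+1}-A\Xi_i\|$ is negligible by (S3). In the same way, Step 1 shows that $\|\Psi_{j+1}-\Xi_0\|$ is negligible.

Now apply (S2) to each term of
$$\phi_{j+1}-\Xi_{j+1}=A^{j+1}(\Psi_{j+1}-\Xi_0)+\sum_{i=0}^jA^{j-i}(A\Xi_i-\Xi_{i+1}).$$
The left side therefore has negligible norm. As $\psi_{j+1}=A\phi_j$, Step 2 follows.

*Step 3: a polynomial in $TA$.*

Write $\approx$ for equality up to a negligible error. Step 2 and (S3) give
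$$\langle\phi_{j+1},\phi_i\rangle\approx\langle A\phi_j,A\phi_i\rangle\approx\langle\phi_j,\phi_{i+1}\rangle.$$
Define a linear functional by $\mathfrak m(t^j)=\langle\phi_j,\phi\rangle$. For a real polynomial $\alpha=\sum\alpha_jt^j$ of degree at most $\ell^3$ with moderate coefficients, put $\phi_\alpha=\sum\alpha_j\phi_j$. Then
$$\mathfrak m(\alpha^2)\approx\|\phi_\alpha\|^2,\qquad\mathfrak m(t\alpha^2)\approx\|A\phi_\alpha\|^2.$$

Let $\Pi(t)=(1-(1-t)^{\ell^2})^\ell$. On $[0,1]$ we have $t(1-\Pi)^2\le\ell t(1-t)^{\ell^2}\le1/\ell$. The Markov–Lukács theorem on non-negative polynomials gives
$$1/\ell-t(1-\Pi)^2=t\alpha^2+(1-t)\beta^2,$$
with real $\alpha,\beta$ of degree at most $\ell^3$. These are bounded on $[1/4,3/4]$, so their coefficients are $e^{O(\ell^3)}$, which is moderate. Applying $\mathfrak m$,
$$\|\phi\|^2/\ell-\|A\phi-A\phi_\Pi\|^2\approx\|A\phi_\alpha\|^2+\|\phi_\beta\|^2-\|A\phi_\beta\|^2.$$
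By (S2), the right side is non-negative up to a negligible error. Finally $t^\ell$ divides $\Pi$, so $A\phi_\Pi=A^\ell\Psi$ with $\Psi=\sum_{j\ge\ell}\Pi_jA^{j+1-\ell}\Psi_j$. ∎

List the large blocks as $R_i=(Q_i,\bar Q_i]$, in increasing order. Abbreviate their operators and weights to $A_i,T_i,L_i$. Let $\mathbb E_i$ be the average with weights proportional to $L_i$. Note that $\bar Q_i/Q_i=H^{o(1)}$.

**Proposition 5.3.** Let $\xi=A^\ell\Psi$ be as in Proposition 5.2. There are $v_i$, structured at length $H^{1/2}Q_i$, such that the functions $e_i=T_i\xi-v_i$ have negligible $[e_i]_{H^{1/4}}$ and
$$\|\mathbb E_ie_i\|\ll L^{-1/2}.$$

*Proof.* Put $M^-=H^{1/5}\bar P^\ell\ge H^{e^{3L}}$, so that $\bar Q_i\le(M^-)^{c_0}$. Let $\Xi_i$ be the lift of $\Psi$ by one prime of $R_i$, and put $v_i=A^\ell\Xi_i$ and $r_i=T_i\Psi-\Xi_i$. Since $A$ commutes with $T_i$, we have $e_i=A^\ell r_i$.

Let $b$ be a product of $\ell$ primes of $R$. In what follows, non-squarefree $b$ contribute $O(K_0^3P_0^{-1/2})$ in $L^2$. Apply 4.3(ii) to $r_i$ at length $M^-$. Since $M^-/b\le H^{1/4}$, we find that $[e_i]_{H^{1/4}}$ is negligible.

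Next let $j\le i$. The function $r_i$ is also tame at length $M^-\bar Q_j$. Apply 4.3(i) and (ii) at this length, with the multiplier $bq$, where $q\in R_j$. The only terms omitted from $r_i^{(bq)}$ are the diagonal ones, which occur when $i=j$, and
$$\sum_{q\in R_i}\pi_q^2D_qU_q=\sum_{q\in R_i}\pi_q^2q=1/L_i.$$
Hence $u=A_je_i-1_{i=j}\xi/L_i$ has moderate norm and negligible $[u]_{H^{1/4}}$.

Both $\xi$ and $v_j$ are structured at length $H^{1/4}$. So (S3) gives
$$\langle e_i,e_j\rangle=\langle A_je_i,\xi\rangle-\langle e_i,v_j\rangle\approx1_{i=j}\|\xi\|^2/L_i.$$
Therefore $\|\mathbb E_ie_i\|^2\approx\|\xi\|^2/\sum_iL_i\ll1/L$. ∎

## 6. Proof of Proposition 3.1

Put $\alpha=\|F\|_{U(H)}$ and $E=\sum(1-|f(p)|)/p$, summed over the primes in all blocks.

Suppose first that $E\ge L^{1/2}$. The Turán–Kubilius inequality and the bound $|f(n)|\le\exp(-\sum_{p\|n}(1-|f(p)|))$ give $\alpha^S\ll\|F\|_1\ll L^{-1/2}$, and we are done.

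So assume $E<L^{1/2}$. For primes in the blocks, multiplicativity gives $\|D_pF-F\|_1\ll1-|f(p)|+Y^{-1/2}$. Also $U_pD_pF=p1_{p\mid n}F$. Let $\mathbb E_R$ average over the small blocks with weights proportional to $L_R$. Using Turán–Kubilius again,
$$\|\mathbb E_RT_RF-F\|_1\ll L^{-1/2},\qquad\mathbb E_i\|A_iF-F\|\ll L^{-1/4}.\tag8$$

Define $\phi$ by $\langle u,\phi\rangle=\int\langle u_x;F_x\rangle_U\,d\mu$, at length $H$. Then $\langle F,\phi\rangle=\alpha^S$, and $\phi\in C\mathcal A(H)$ by (5). By (8), some small block $R$ has $|\langle F,A_R\phi\rangle|\ge\alpha^S-O(L^{-1/2})$. Apply Propositions 5.2 and 5.3 with $A=A_R$. By these and (8), the quantities
$$\langle F,A\phi\rangle,\qquad\langle F,\xi\rangle,\qquad\mathbb E_i\langle F,T_i\xi\rangle,\qquad\mathbb E_i\langle F,v_i\rangle$$
agree up to $O(L^{-1/4})$. Fix $i$ with $|\langle F,v_i\rangle|\ge\alpha^S-O(L^{-1/4})$. Put $M=H^{1/2}Q_i$, which lies in the required range.

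Choose a negligible $\beta\ge\max([e_i]_{H^{1/4}},1/K_0)$, and let $g$ be the $(\beta^{-1/2},M)$-projection of $F$. Then $\langle F-g,v_i\rangle$ is negligible by (S3), and $\langle g,e_i\rangle\ll\beta^{1/2}$. Also $\|A_ig\|\ll1$ by 4.3(i). Thus
$$\langle F,v_i\rangle\approx\langle g,T_i\xi\rangle=\langle A_ig,A\phi\rangle+O(\ell^{-1/2}).$$

Let $g'$ be the simple approximation to $F$ at length $M$ from Lemma 3.3(b). Lemma 2.3 gives $[g-g']_M\ll L^{-c}$, so $[A_i(g-g')]_{H^{1/2}}\ll L^{-c}$ by 4.3(ii). Since $A\phi\in C\mathcal A(H^{1/2})$,
$$\alpha^S\le\mathbb E_{p\in R}\mathbb E_{q\in R_i}|\langle D_qg',D_p\phi\rangle|+O(L^{-c}).\tag9$$

In $\langle G,D_p\phi\rangle=\int\langle(U_pG)_x;F_x\rangle_U\,d\mu$, split the increments into residue classes modulo $p$. The Gowers–Cauchy–Schwarz and Hölder inequalities give
$$|\langle G,D_p\phi\rangle|\le\|G\|_{U(H/p)}\Big(\int\mathbb E_{y\,(p)}|F_x(p\cdot+y)|_U^S\,d\mu\Big)^{1-1/S}.$$
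By 4.3(iv), the integral has average $\alpha^S+O(\eta)$ over $p$. For $G=D_qg'$, Lemma 3.2(b) lets us replace the length $H/p$ by the much shorter length $M/q$. Then 4.3(iii) gives
$$\mathbb E_q\|D_qg'\|_{U(H/p)}^S\le\|g'\|_{U(M)}^S+O(\eta^{1/2})\le\|F\|_{U(M)}^S+O(1/L).$$
Hölder's inequality in (9) now yields $\alpha^S\le\|F\|_{U(M)}\,\alpha^{S-1}+O(L^{-c})$. Hence $\alpha\le\|F\|_{U(M)}+O(L^{-c/S})$. This proves Proposition 3.1 and Theorem 1. ∎

## 7. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* This deduction is standard; compare [T2, §3] and [Fr, Theorem 1.8]. Pass to any sequence $X\to\infty$ along which all the limits
$$C(t)=\lim\frac1{\log X}\sum_{n\le X}\frac1n\prod_jf_j(a_jn+tb_j)\qquad(t\in\mathbb N)$$
exist. We must show that $C(1)=0$. We quote two results.

- *Entropy decrement* ([T1], in the form [Te, Lemma 3.1]): $|C(1)|\le\mathbb E^{\log}_{p\le P}|C(p)|+o(1)$ as $P\to\infty$, where the average has weights $1/p$.
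- *Uniformity of the primes* (Green, Tao and Ziegler; see [TT2, Lemma 5.3]): let $\vartheta(n)=1_{n\text{ prime}}\log n$ and $W=\prod_{p\le w}p$. Then $\max_{r\le W,\,(r,W)=1}\|\frac{\varphi(W)}W\vartheta(W\cdot+r)-1\|_{U^{k+1}[P]}\to0$ as $P\to\infty$ and then $w\to\infty$.

Put $a=\prod a_j$ and $c_j=ab_j/a_j$. Let $F_j(m)=f_j(a_jm/a)$ when the argument is an integer, and $F_j(m)=0$ otherwise. Put $c_0=0$ and $F_0=1_{a\mid m}$. Then $C(t)$ is $a$ times the logarithmic mean of $\prod_{j=0}^kF_j(m+c_jt)$, and the $c_j$ are distinct.

The generalised von Neumann inequality bounds $\mathbb E_{t\le P}|C(t)|$ by a constant times the mean $U^{k+1}$ norm of $f_1$ on intervals of length $\asymp P$. By Theorem 1, this tends to 0.

Next, by shift invariance, $|C(Wt+r)|^2$ is $a^2$ times an average of products of the type in Lemma 2.1, with $k+1$ factors and arbitrarily large $M$. So its correlation with any weight in $t$ is bounded by a constant times the $U^{k+1}$ norm of that weight. Hence
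$$\limsup_P\mathbb E_{t\le P}\,\vartheta(t)|C(t)|^2\le\frac W{\varphi(W)}\limsup_P\mathbb E_{t\le P}|C(t)|^2+o_{w\to\infty}(1).$$
The first term on the right is 0. Let $w\to\infty$. Partial summation and the entropy decrement inequality give $C(1)=0$. ∎

*Proof of Theorem 3.* Suppose $r(k,3,p)\to\infty$ along a sequence of primes. For each such $p$, take a character modulo $p$ whose kernel is the group of $k$-th power residues. A subsequence converges pointwise to a completely multiplicative $f$ with $f^k=1$, which never equals 1 at three consecutive integers. We show that this is impossible, following [KM, §2.1].

The integers $j$ for which $\mathbb D(f^j,\chi;\infty)<\infty$ for some Dirichlet character $\chi$ form a group $d\mathbb Z$, with $d\mid k$. If $d\nmid j$, then $f^j$ is non-pretentious. This follows by applying [KM, Lemma 3.1] to $f^j\bar\chi$, redefined as 1 at the primes dividing the modulus of $\chi$. That lemma states that if $h^m=1$, then
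$$\inf_{|t|\le X}\mathbb D(h,n^{it};X)\ge\frac1{2m}\min\big(\sqrt{\log\log X},\ \mathbb D(h,1;X)\big)-O_m(1).$$

Choose $\chi$ modulo $q$ with $\mathbb D(f^d,\chi;\infty)<\infty$. The set $\mathcal S=\{p:f(p)^d\ne\chi(p)\}$ has $\sum_{p\in\mathcal S}1/p<\infty$. Some prime $p\equiv-1\pmod q$ lies outside $\mathcal S$, so $\chi(-1)^k=1$. Since $k$ is odd, $\chi(-1)=1$.

Now presieve. Choose $N>q$ with $\sum_{p\in\mathcal S,\,p>N}1/p<1/6$, put $B=(N!)^k$, and consider
$$n_2=Bm+1,\qquad n_1=Bn_2-1,\qquad n_3=Bn_2+1.$$
These forms in $m$ are pairwise non-proportional, coprime to $N!$, and congruent to $\pm1$ modulo $q$. For $p>N$,
$$\sum_{m\le X,\ p\mid n_i}\frac1m\le\frac{\log X+O_B(1)}p.$$
So the set $\mathcal M$ of $m$ with $f(n_1)^d=f(n_2)^d=f(n_3)^d=1$ has lower logarithmic density at least $1/2$.

Finally, expand
$$1_{f(n_1)=f(n_2)=f(n_3)=1}=k^{-3}\sum_{j_1,j_2,j_3\bmod k}f(n_1)^{j_1}f(n_2)^{j_2}f(n_3)^{j_3}.$$
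By Theorem 2, every term in which some $j_i$ is not divisible by $d$ has logarithmic mean zero. The other terms sum to $d^{-3}1_{\mathcal M}(m)$. Hence $f(n_1)=f(n_2)=f(n_3)=1$ for some $m$. Since $f(B)=1$, the function $f$ equals 1 at $Bn_2-1$, $Bn_2$ and $Bn_2+1$, a contradiction. ∎

## References

- [FH] N. Frantzikinakis, B. Host, The logarithmic Sarnak conjecture for ergodic weights, *Ann. of Math.* 187 (2018).
- [Fr] N. Frantzikinakis, Ergodicity of the Liouville system implies the Chowla conjecture, arXiv:1611.09338.
- [Go] W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn–Banach theorem, *Bull. LMS* 42 (2010).
- [Gr] R. L. Graham, On quadruples of consecutive $k$th power residues, *Proc. AMS* 15 (1964).
- [Hi] A. Hildebrand, On consecutive $k$th power residues II, *Michigan Math. J.* 38 (1991).
- [KM] O. Klurman, A. P. Mangerel, On the orbits of multiplicative pairs, arXiv version of October 2018.
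- [LL] D. H. Lehmer, E. Lehmer, On runs of residues, *Proc. AMS* 13 (1962).
- [LLMS] D. H. Lehmer, E. Lehmer, W. H. Mills, J. L. Selfridge, Machine proof of a theorem on cubic residues, *Math. Comp.* 16 (1962).
- [LSS] J. Leng, A. Sah, M. Sawhney, Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm, arXiv:2402.17994.
- [MR] K. Matomäki, M. Radziwiłł, Multiplicative functions in short intervals, *Ann. of Math.* 183 (2016).
- [MRT] K. Matomäki, M. Radziwiłł, T. Tao, Fourier uniformity of bounded multiplicative functions in short intervals on average, *Invent. Math.* 220 (2020).
- [MRTTZ] K. Matomäki, M. Radziwiłł, T. Tao, J. Teräväinen, T. Ziegler, Higher uniformity of bounded multiplicative functions in short intervals on average, *Ann. of Math.* 197 (2023).
- [O] OpenAI, Ordinary two-point correlations of multiplicative functions, preprint (2026).
- [P] C. Pilatte, Improved bounds for the Fourier uniformity conjecture, arXiv:2604.26564.
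- [T1] T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, *Forum Math. Pi* 4 (2016).
- [T2] T. Tao, Equivalence of the logarithmically averaged Chowla and Sarnak conjectures, arXiv:1605.04628.
- [Te] J. Teräväinen, On the Liouville function at polynomial arguments, arXiv:2010.07924.
- [TT1] T. Tao, J. Teräväinen, The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures, *Duke Math. J.* 168 (2019).
- [TT2] T. Tao, J. Teräväinen, Odd order cases of the logarithmically averaged Chowla conjecture, arXiv:1710.02112.
- [TTV] L. Trevisan, M. Tulsiani, S. Vadhan, Regularity, boosting, and efficiently simulating every high-entropy distribution, *CCC* (2009).
- [W1] M. Walsh, Phase relations and pyramids, preprint (2023).
- [W2] M. Walsh, Stability under scaling in the local phases of multiplicative functions, preprint (2023).
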